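\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\pp}{\mathbf{p}}
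\newcommand{\Lo}{\mathring{L}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\jb}[1]{\langle#1\rangle}

\title{Energy minimization by slowly rotating stationary vacuum exteriors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a sphere enclosing the horizon of a Schwarzschild slice. We show that every maximal slice of a stationary vacuum spacetime which is close to Schwarzschild outside this sphere has strictly least ADM energy among the maximal, outer-minimizing extensions of its Bartnik data that obey the dominant energy condition. The competing extensions need have no symmetry and need not be close to the stationary one in any sense. As an application we find that, in the maximal setting, the Bartnik energy of a Boyer--Lindquist sphere at any given distance from the horizon of a sufficiently slowly rotating Kerr black hole is the Kerr mass.
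\end{abstract}

\maketitle

\section{Motivation and statement of the results}

Bartnik \cite{Bar89,Bar97} defined the quasilocal mass of a region in an initial data set by minimizing the total mass of its asymptotically flat extensions. He conjectured that the minimum is attained by a slice of a stationary vacuum spacetime. For time-symmetric data near the Euclidean sphere, Wiygul \cite{Wiy} computed the mass of the static vacuum extension to second order. This bounds the Bartnik mass from above, and it would determine it to that order if the extension were known to minimize.

The present article concerns the question of minimality for rotating black holes. Its basic instance is the following: if we keep a neighborhood of the horizon in a Kerr slice and replace everything outside, can we lower the energy? We show that for slow rotation we cannot, so long as the new slice is maximal, like the old one.

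\subsection*{Basic definitions and notation}
On $\R^3$, with Euclidean metric $\delta$, set $r:=\abs{x}$, $\jb{x}:=(1+r^2)^{1/2}$, $B_a:=\{r<a\}$, and
\[
\norm{F}_{l,\tau}:=\sum_{i\le l}\sup\jb{x}^{\tau+i}\abs{\partial^iF}.
\]
We fix $\tau\in(1/2,1)$. By scaling, it suffices to consider the Schwarzschild solution of mass $2$, whose spatial metric and lapse are
\[
b_0:=\phi_0^4\delta,\qquad \phi_0:=1+\frac1r,\qquad V_0:=\frac{r-1}{r+1}.
\]
Its horizon is the unit sphere, of area $64\pi$. We fix an open set $\Omega\supset\overline{B_1}$ whose closure is a smoothly embedded closed ball, and we set $\Sigma:=\partial\Omega$ and $M:=\R^3\setminus\Omega$. The unit normal $\nu$ of $\Sigma$ points into $M$, and $H=\div\nu$ is the mean curvature (the sign is opposite to that in \cite{Wiy}). We write $\Lo_Xg$ for the $g$-trace-free part of the Lie derivative $L_Xg$.

By \emph{maximal data} on $M$ we mean a smooth metric $g$ and a smooth symmetric tensor $k$ such that $\tr_gk=0$, the scalar curvature $R$ is integrable, and $\norm{g-\delta}_{2,\tau'}+\norm{k}_{1,1+\tau'}<\infty$ for some $\tau'>1/2$. We set
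\[
2\mu:=R-\abs{k}^2\qquad\mbox{and}\qquad J:=\div k.
\]
We write $m[g]$ for the ADM energy and, when $J$ is integrable, $\pp$ for the ADM linear momentum. Given maximal data $(b,\kappa)$, we call maximal data $(g,k)$ an \emph{admissible extension} of the Bartnik data of $(b,\kappa)$ if
\begin{enumerate}[(a)]
\item $\mu\ge\abs{J}$ on $M$;
\item $g$ and $b$ induce the same metric on $\Sigma$, and $H_b-H_g\ge\abs{k(\nu,\cdot)-\kappa(\nu,\cdot)}$ there, the two unit normals being identified;
\item $\Sigma$ is outer-minimizing in $(M,g)$, meaning that no surface enclosing it has less area.
\end{enumerate}
Condition (b) is the dominant energy condition across $\Sigma$. It holds in particular when the boundary data match exactly. The \emph{Bartnik energy} of the data is the infimum of $m[g]$ over admissible extensions. We call two data sets \emph{equivalent} if they differ by a diffeomorphism of $M$ fixing $\Sigma$ pointwise.

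A \emph{maximal stationary vacuum triple} $(b,V,X)$ consists of a smooth metric, positive function, and vector field on $M$ such that $\div_bX=0$ and
\[
-V^2dt^2+b_{il}(dx^i+X^idt)(dx^l+X^ldt)
\]
is Ricci-flat. For a suitable choice of normal, the slice $\{t=0\}$ carries the data $(b,\kappa)$ with
\begin{equation}\label{kappa}
\kappa:=-\frac{1}{2V}\Lo_Xb.
\end{equation}
Up to a divergence and a term quadratic in $\div X$, the Einstein--Hilbert action of such a spacetime metric is
\begin{equation}\label{action}
\Acal[g,V,X]:=\int\Big(VR_g+\frac{\abs{\Lo_Xg}^2}{4V}\Big)\,dv_g.
\end{equation}
Hence a maximal stationary vacuum triple is critical for $\Acal$ under compactly supported variations.

\subsection*{Earlier work}
That $(b_0,0)$ minimizes energy follows from the Riemannian Penrose inequality \cite{HI,Bray}. Once there is rotation, this inequality is no longer sharp, nor is its recently announced spacetime form \cite{OAI}: for Kerr they yield only the irreducible mass. The inequalities known to us that do detect angular momentum, such as those of \cite{Dain,KSW}, require the competitor to be axisymmetric.

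As for Bartnik's problem itself, minimizers are stationary under natural hypotheses \cite{An,HL}, though they need not exist \cite{AJ}. Static and stationary vacuum extensions of data near Schwarzschild spheres were constructed in \cite{AAEH,Ell}. The closest result to ours is that of An and Huang \cite{AH}. They prove, in the time-symmetric setting, that a strictly stable static vacuum metric and its static neighbors minimize mass within a $C^{2,\alpha}$ neighborhood. Our theorem allows rotation and does not confine the competitor to any neighborhood.

\subsection*{Results}

\begin{theorem}[Minimality of stationary exteriors]\label{main}
There exist an integer $l$ and $\epsilon_0>0$, depending only on $\Omega$ and $\tau$, with the following property. Let $(b,V,X)$ be a maximal stationary vacuum triple on $M$ with
\[
\norm{b-b_0}_{l,\tau}+\norm{V-V_0}_{l,\tau}+\norm{X}_{l,\tau}<\epsilon_0.
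\]
Then every admissible extension $(g,k)$ of the Bartnik data of $(b,\kappa)$ satisfies
\begin{equation}\label{mainineq}
m[g]\ge m[b]+\min\{\abs{\pp}^2,\epsilon_0\},
\end{equation}
where $\pp$ is the momentum of $(g,k)$. Equality holds only if $(g,k)$ is equivalent to $(b,\kappa)$. In particular, if $\Sigma$ is outer-minimizing in $(M,b)$, then the Bartnik energy is $m[b]$, and it is attained only by $(b,\kappa)$, up to equivalence.
\end{theorem}

\begin{cor}[Bartnik energy of spheres in Kerr]\label{kerr}
Given $\mathsf m>0$ and $\mathsf r_*>2\mathsf m$ there is $a_0>0$ such that the following holds for $\abs{a}<a_0$. The Boyer--Lindquist sphere $\{\mathsf r=\mathsf r_*\}$ in the Kerr slice with mass $\mathsf m$ and rotation parameter $a$ has Bartnik energy $\mathsf m$, and the Kerr exterior is the only minimizer, up to equivalence.
\end{cor}

\begin{remark}[Angular momentum without symmetry]
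If $A$ is the horizon area and $\mathcal J=a\mathsf m$, then $\mathsf m^2=A/16\pi+4\pi\mathcal J^2/A$. Thus Corollary \ref{kerr} gives the sharp Penrose inequality with angular momentum for every admissible extension of a slowly rotating Kerr core, with no symmetry assumed outside the core.
\end{remark}

\begin{remark}[Scope]
Since $m[b]$ is near $2$, \eqref{mainineq} bounds the invariant mass $(m[g]^2-\abs{\pp}^2)^{1/2}$ below by $m[b]$ whenever $\abs{\pp}^2\le\epsilon_0$. For larger momenta we bound only the energy. We do not treat nonmaximal extensions, so Bartnik's conjecture for these data is proved here only in the maximal setting. The constant $\epsilon_0$ is not explicit, and it is small enough that $M$ avoids the ergoregion.
\end{remark}

\subsection*{Outline}
We argue by contradiction. In Section 2 we use the Penrose inequality to show that a competitor of low energy is conformal to a metric of small mass. This conformal reduction goes back to \cite{BM,Bray}, and Dong \cite{Dong} used it to study stability of the Penrose inequality.

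In Section 3 we compare the competitor with the stationary exterior by means of harmonic coordinates and a harmonic spinor. The use of the inequality of \cite{BKKS} to obtain such coordinates off a small set is due to Dong and Song \cite{DS}. We need, however, to measure the distance to the stationary solution rather than to the flat one, and we do so by an \emph{excess} $E$.

In Section 4 we expand the energy, up to an error $o(E)$, using the spinorial form \cite{Wit,Nes} of the Regge--Teitelboim Hamiltonian \cite{RT}. The rough part of the competitor enters this expansion with a favorable sign. In Section 5 we study the second variation at Schwarzschild, and in Section 6 we pass to a limit and finish the proof. This separation of a second variation from a nonnegative concentrated part has a model in the sufficiency theorem of \cite{GM} for strong local minima. Section 7 treats Kerr. The appendix collects the identities we need for spinors and frames.

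\section{Filling in and conformal reduction}

Suppose that Theorem \ref{main} is false. Then there are maximal stationary vacuum triples $(b_j,V_j,X_j)$ converging to $(b_0,V_0,0)$ in every norm $\norm{\cdot}_{l,\tau}$, and admissible extensions $(g_j,k_j)$, none equivalent to $(b_j,\kappa_j)$, such that
\begin{equation}\label{contra}
m[g_j]\le m[b_j]+\min\{\abs{\pp_j}^2,1/j\}.
\end{equation}
Note that $m[b_j]\to2$. This sequence is fixed through Section 6. We suppress $j$, take it large, and pass to subsequences freely. The letters $c,C$ denote positive constants independent of $j$, and $\epsilon$ denotes any positive quantity tending to zero. We write $A\lesssim B$ for $A\le CB$, and $o(B)$ for a quantity bounded by $\epsilon B$.

Fix radii $1<r_0<r_1<r_2<r_3$ with $\overline{B_{r_3}}\subset\Omega$. Redefine $\phi_0$ on $B_{1/2}$ so that it is smooth, radial, and superharmonic on $\R^3$, with $\Delta\phi_0<0$ on $\overline{B_{1/4}}$. Redefine $V_0$ on $B_{r_0}$ so that it is smooth and positive. Then $b_0=\phi_0^4\delta$ has scalar curvature $8q_0$, where $q_0:=-\phi_0^{-5}\Delta\phi_0\ge0$ is supported in $\overline{B_{1/2}}$.

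\begin{lemma}[Fill-in]\label{fill}
The triple $(b,V,X)$ has a $C^9$ extension to $\R^3$, smooth on each side of $\Sigma$, which converges to $(b_0,V_0,0)$ in $\norm{\cdot}_{9,\tau}$ and smoothly on compact subsets of $\Omega$, and which has the following property. Define $\kappa$ by \eqref{kappa} and set $q:=(R_b-\abs{\kappa}^2)/8$. Then $q\ge0$, $q=0$ on $M$, and $q\le\epsilon\Delta_b\beta$ off $B_{1/2}$ for a fixed $C^2$ function $\beta$ v	anishing on $M$.
\end{lemma}

\begin{proof}
Solve $\Delta_{b_0}\varrho=1$ on $\Omega\setminus B_{1/4}$, with $\varrho=0$ on $\Sigma$ and $\varrho$ a large constant on $\partial B_{1/4}$. Then $\varrho$ is positive off $\Sigma$ and vanishes simply on $\Sigma$. Extend it smoothly and positively over $B_{1/4}$, and let $\beta$ be $\varrho^{10}$ on $\Omega$ and $0$ on $M$. For all metrics $b$ near $b_0$ we have $\Delta_b\beta\ge c\varrho^8$ on $\Omega\setminus B_{1/4}$.

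Now extend $(b-b_0,V-V_0,X)$ by a continuous linear extension operator. The resulting $q$ vanishes on $M$, so $\abs{q-q_0}\le\epsilon_j\varrho^8$ on $\Omega$ for some $\epsilon_j\to0$. Replace $b$ by $f^4b$, where $f:=1-C\epsilon_j\beta$. This does not change $\abs{\kappa}^2$, and it replaces $q$ by
\[
f^{-4}q+\tfrac18(f^{-4}-1)\abs{\kappa}^2+C\epsilon_jf^{-5}\Delta_b\beta.
\]
For large $C$ this is nonnegative off $B_{1/4}$. It is positive on $\overline{B_{1/4}}$ because $q_0$ is, and it is at most $\epsilon\varrho^8$ off $B_{1/2}$.
\end{proof}

After a diffeomorphism of $M$ fixing $\Sigma$ we may assume that $g=b$ at points of $\Sigma$. We extend $(g,k)$ by $(b,\kappa)$ over $\Omega$, and we write $N$ for $\R^3$ with these data. The metric $g$ is Lipschitz. The distributional scalar curvature of $g$ and the distributional divergence of $k$ are the measures
\begin{equation}\label{measures}
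d\Rcal=(8q+\abs{k}^2)\,dv_g+2\,d\mu
\qquad\mbox{and}\qquad
\div_b\kappa\,dv_b+dJ.
\end{equation}
Here $\div_b\kappa$ vanishes on $M$, and
\[
d\mu:=\mu1_M\,dv_g+(H_b-H_g)\,dA_\Sigma,\qquad
dJ:=J1_M\,dv_g+(k-\kappa)(\nu,\cdot)\,dA_\Sigma .
\]
Admissibility gives $\abs{dJ}\le d\mu$. In particular $\Rcal\ge0$.

The solutions of elliptic equations that we use on $N$ are smooth up to $\Sigma$ from each side (compare \cite[Section 3]{HMT}). The scalar solutions are $C^{1,1}$, and the spinors are Lipschitz. They have the usual asymptotics \cite{Bar86} at a rate $\tau'\in(1/2,\tau]$ that may depend on $j$. Boundary terms at infinity that are quadratic in decaying quantities therefore vanish, and we omit them without comment.

We use the Penrose inequality in the following form. Let $g'$ be an asymptotically flat metric on $\R^3$, with the same regularity as $g$ and with nonnegative distributional scalar curvature, in which $\partial B_{3/4}$ has negative mean curvature. Then
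\begin{equation}\label{penrose}
m[g']\ge\sqrt{A/16\pi},\qquad A:=\inf\{\abs{\partial F}_{g'}: F\supset B_{3/4}\mbox{ bounded}\}.
\end{equation}
For smooth metrics this is Bray's theorem \cite{Bray}, applied to the outermost minimal surface, which encloses $B_{3/4}$. The corner is removed by Miao's approximation \cite{Miao}. The approximating metrics have nonnegative scalar curvature and converge uniformly, smoothly away from $\Sigma$, and in mass; see also \cite{MM}.

Let $v$ solve $\Delta_gv=qv$ with $v\to1$ at infinity, so that $0<v\le1$. Set $\bar g:=v^4g$ and $\phi:=1/v$. Then
\begin{equation}\label{conf}
d\bar\Rcal=v^2(\abs{k}^2dv_g+2\,d\mu)\ge0
\qquad\mbox{and}\qquad
\Delta_{\bar g}\phi=-q\phi^5 .
\end{equation}

\begin{prop}[Small conformal mass]\label{small}
We have $0\le m[\bar g]\to0$, $v\ge c$, and $\int\abs{\nabla v}^2dv_g\le C$. Moreover $\phi\to\phi_0$ smoothly on compact subsets of $\Omega$.
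\end{prop}

\begin{proof}
Set $v_0:=1/\phi_0$ and $\sigma:=q_0v_0\,dv_{b_0}=-\Delta\phi_0\,dx$, a measure of mass $4\pi$. Let $z>0$ solve $-\Delta_gz\,dv_g=\sigma$ and vanish at infinity, and let $\alpha$ be its mean over the unit sphere. For $g=b_0$ the solution is $1-v_0$, with mean $1/2$. We first show that $\limsup\alpha\le1/2$.

By Harnack's inequality and interior estimates, $\hat z:=z/(1+\alpha)$ is bounded in $C^2(B_{r_1})$. For small $t>0$, independent of $j$, we may therefore apply \eqref{penrose} to $g':=(1+t\hat z)^4g$, whose energy is $m[g]+2t/(1+\alpha)$. Choose a constant $K$ so large that
\[
\tilde z(x):=\big(\hat z(x/r)-K\abs{r-1}\big)_+
\]
is at most $\hat z$ and is supported in $B_{r_1}$. Let $F\supset B_{3/4}$ be bounded. We have
\[
\abs{\partial(F\cap\Omega)}_g+\abs{\partial(F\cup\Omega)}_g\le\abs{\partial F}_g+\abs{\Sigma}_g,
\]
so condition (c) gives $\abs{\partial(F\cap\Omega)}_g\le\abs{\partial F}_g$. Hence
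\[
\abs{\partial F}_{g'}\ge\abs{\partial F}_g+4t\int_{\partial F}\tilde z\,dA_g
\ge(1-\epsilon)\int_{\partial(F\cap\Omega)}(1+4t\tilde z)\,dA_{b_0}.
\]
The surface $\partial(F\cap\Omega)$ projects radially onto the unit sphere. On it we have $r^2\phi_0^4\ge16(1+c(r-1)^2)$, and so
\[
r^2\phi_0^4(1+4t\tilde z)\ge16\big(1+4t\hat z(x/r)-Ct^2\big).
\]
Thus $A\ge64\pi(1+4t\alpha/(1+\alpha)-Ct^2-\epsilon)$. Since $m[g]\le2+\epsilon$, inequality \eqref{penrose} yields
\[
\frac{2\alpha-1}{1+\alpha}\le Ct+\frac{\epsilon}{t}.
\]
Letting $j\to\infty$ and then $t\to0$ proves the claim.

It follows that $z$ subconverges on $B_{r_1}$. The limit differs from $1-v_0$ by a $b_0$-harmonic function, whose spherical means are constant, and so nonpositive. As $\sigma$ is radial,
\[
\int z\,d\sigma\le\int(1-v_0)\,d\sigma+\epsilon.
\]

Now $m[\bar g]=m[g]-2\gamma$, where $4\pi\gamma=\int(\abs{\nabla v}^2+qv^2)\,dv_g$ is the flux of $\nabla v$ at infinity. From $\int\abs{\nabla(1-v-z)}^2\ge0$ we get $\int\abs{\nabla v}^2\ge\int(2(1-v)-z)\,d\sigma$. Therefore
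\[
4\pi\gamma\ge\int\big[2(1-v)v_0-(1-v_0)v_0+v^2\big]q_0\,dv_{b_0}-\epsilon
=4\pi+\int(v-v_0)^2q_0\,dv_{b_0}-\epsilon .
\]
On the other hand $m[\bar g]\ge0$ by the positive mass theorem with corners \cite{Miao,ST}, so $\gamma\le1+\epsilon$. Hence $\gamma\to1$, $m[\bar g]\to0$, and $v\to v_0$ in $L^2(B_{1/4})$.

By interior estimates and unique continuation for $\Delta_{b_0}-q_0$, we have $v\to v_0$ smoothly on compact subsets of $\Omega$. Finally, by Lemma \ref{fill} the function $v-\epsilon\beta$ is superharmonic off $B_{1/2}$, so $v\ge c$ everywhere.
\end{proof}

Thus $g$ and $\bar g$ are uniformly equivalent. For Lipschitz $F=O(r^{-\tau'})$, equation \eqref{conf} gives $\abs{\int Fq\phi^5dv_{\bar g}}\le C\norm{\nabla F}_{L^2(N)}$. Together with the Poincar\'e--Sobolev inequality on $\Omega$, this yields
\begin{equation}\label{poin}
\norm{F}_{L^6(\Omega)}\le C\norm{\nabla F}_{L^2(N)} .
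\end{equation}

\section{Coordinates and the excess}

In this section derivatives, norms, and volumes on $N$ refer to $\bar g$. Let $\psi$ be a harmonic spinor asymptotic to a constant unit spinor, and set $s:=\abs{\psi}$. Let $U=(u^1,u^2,u^3)$ be a harmonic map asymptotic to the identity. It is proper, and it is a diffeomorphism near infinity. Set $\Lambda_i:=\abs{\nabla^2u^i}^2/\abs{\nabla u^i}$ and $\Lambda:=\sum_i\Lambda_i$. Then
\begin{gather}
\Delta s^2=2\abs{\nabla\psi}^2+\tfrac12s^2\bar\Rcal,\qquad
16\pi m[\bar g]=\int4\abs{\nabla\psi}^2+\int s^2d\bar\Rcal,\label{witten}\\
16\pi m[\bar g]\ge\int\Lambda_i+\int\abs{\nabla u^i}\,d\bar\Rcal.\label{bkks}
\end{gather}
The first line is Witten's formula with a corner \cite{Wit,ST,LL}, and it implies $s\le1$. The second is the inequality of \cite{BKKS} in the form proved in \cite{HMT}, which allows a corner and holds on any manifold without nonseparating spheres.

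Where $\psi\ne0$ it determines an oriented orthonormal frame $e_a$ (Appendix \ref{app}). We set
\[
\omega_{abc}:=\langle\nabla_{e_a}e_b,e_c\rangle,\qquad P^i_a:=e_a(u^i),\qquad \Theta:=(P,s),\qquad\rho:=\abs{\Theta-(I,1)},
\]
with $\rho:=1$ where $\psi=0$. We choose the constant spinor so that $P\to I$ at infinity. We are free to compose $U$ with a rigid motion, provided we rotate the frame accordingly, and doing so does not change $\rho$.

On the open set $G:=\{\rho<1/10\}$ the map $U$ is an orientation-preserving, uniformly bi-Lipschitz local chart. We denote its coordinates by $y$, derivatives in them by $\partial$, and their volume form by $dy$. On $G$ the quantities $\abs{\nabla\Theta}^2$ and $\abs{\nabla\psi}^2+\Lambda$ are comparable.

The same constructions for $b$ produce $\bar b,\phi_b,\psi_b,\Theta_b,\omega_b$, and $U_b$, which we normalize by $U_b(0)=0$. These converge to their counterparts for $b_0$, by the standard isomorphism theorems in weighted spaces. In particular $U_b$ is a diffeomorphism converging to the identity, and we adopt it as the coordinate system $x$ of the background. Thus from now on $x$ is $\bar b$-harmonic, and
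\[
(b,V,X,\phi_b,\Theta_b)\to(b_0,V_0,0,\phi_0,(I,1))
\]
in $\norm{\cdot}_{5,\tau}$ and smoothly on compact subsets of $\Omega$. The domain $\Omega$ now moves slightly with $j$, which affects no constants. We identify these domains by means of $U_b$ when we take limits. The differences to be estimated are
\[
\theta:=\Theta-\Theta_b(U),\quad \zeta:=\phi-\phi_b(U)\quad\mbox{on }N,\qquad
\xi:=U-x,\quad\dot\phi:=\phi-\phi_b\quad\mbox{on }\Omega .
\]

Given a small $\eta>0$, choose $\eta'\in(0,\eta)$ and a nonincreasing cutoff $\chi=\chi(\rho)$ such that $\chi=1$ for $\rho\le\eta'$, $\chi=0$ for $\rho\ge\eta$, and $\abs{\rho\chi'}\le\eta$. This is possible with a cutoff that is logarithmic in $\rho$. Set $\Scal:=\{\eta'\le\rho\le\eta\}$ and
\[
E_0:=\int\chi\abs{\nabla\theta}^2+\int(1-\chi)\big(\abs{\nabla\psi}^2+\Lambda\big).
\]
Let $E_*$ be the same expression with the constant $(I,1)$ in place of $\Theta_b$. By \eqref{witten} and \eqref{bkks}, $E_*\lesssim m[\bar g]\to0$. Constants may depend on $\eta$, except for those written $C_0$.

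\subsection*{The exceptional set}
For $F$ supported in $G$ define $U_\#F(y):=\sum_{U(x)=y}F(x)$. Then $\abs{\partial U_\#F}\lesssim U_\#\abs{\nabla F}$. Applying the Euclidean $W^{1,1}$ Sobolev inequality to $U_\#\abs{F}$, we get $\norm{F}_{L^{3/2}}\lesssim\norm{\nabla F}_{L^1}$ for compactly supported Lipschitz $F$. Applied to $F^4$, this gives
\begin{equation}\label{sob}
\norm{F}_{L^6(N)}\lesssim\norm{\nabla F}_{L^2(N)}.
\end{equation}
By approximation, \eqref{sob} holds for all Lipschitz $F=O(r^{-\tau'})$ supported in $G$.

\begin{lemma}[Size of the exceptional set]\label{bad}
Let $\Ecal$ be either $E_*$ or $E_0$, and suppose that $\Ecal\le1$.
\begin{enumerate}[(i)]
\item $\abs{\Scal}\lesssim\Ecal^3$, $\ \int_\Scal\abs{\nabla\Theta}^2\le C_0\Ecal$, $\ \int\abs{\nabla\chi}^2\lesssim\Ecal$, and $\int\abs{\nabla\chi}\lesssim\Ecal^2$.
\item $\int(1-\chi)\jb{U}^{-2}\abs{\nabla U}^2\lesssim\Ecal^2$.
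\item $\int_{\Omega\cap\{\chi<1\}}(1+\abs{\nabla U}^3)\lesssim\Ecal^3$.
\item $\norm{U_\#\chi-1}_{L^{3/2}(\R^3)}\lesssim\Ecal^2$. There is a set $Y\subset\R^3$, each point of which has exactly one preimage in $\{\chi>0\}$, at which $\chi=1$, such that $\R^3\setminus Y$ and $\Xcal:=\{\chi>0\}\setminus U^{-1}(Y)$ have volume $\lesssim\Ecal^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $E_0$; the proof for $E_*$ is the same.

(i) Let $F:=\beta_1(\abs{\theta})\beta_2(\rho)$, where $\beta_1$ rises from $0$ to $1$ on $[\eta'/4,\eta'/2]$ and $\beta_2$ falls from $1$ to $0$ on $[\eta,2\eta]$. Since $\abs{\theta}$ and $\rho$ differ by at most $\epsilon$, we have $F=1$ on $\Scal$. The first factor varies only where $\chi=1$, and the second only where $\chi=0$. Hence $\int\abs{\nabla F}^2\lesssim\Ecal$, and \eqref{sob} bounds $\abs{\Scal}$. On $\Scal$ we have
\[
\abs{\nabla\Theta}^2\le2\chi\abs{\nabla\theta}^2+C_0(1-\chi)(\abs{\nabla\psi}^2+\Lambda)+\epsilon,
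\]
which gives the second estimate. The other two follow from these.

(ii) Integrate $\div(\arctan(u^i)\nabla u^i)=\abs{\nabla u^i}^2/(1+(u^i)^2)$ against the compactly supported function $1-\chi$, and use (i).

(iii) Apply \eqref{poin} to $1-\chi$ and to $(\abs{\nabla u^i}^{1/2}-2)_+$. The latter is supported in $\{\chi=0\}$, and its squared gradient is at most $\Lambda_i$. Then add the contribution of $\Scal$.

(iv) The function $U_\#\chi-1$ has compact support, and its gradient has $L^1$ norm $\lesssim\Ecal^2$. This gives the first estimate. Off $U(\Scal)$ the function $U_\#\chi$ counts the preimages in $\{\chi>0\}$. Take $Y:=\{U_\#\chi=1\}\setminus U(\Scal)$, so that $\abs{\R^3\setminus Y}\lesssim\Ecal^3$. By H\"older's inequality, $\abs{\Xcal\setminus\Scal}\lesssim\int_{\R^3\setminus Y}U_\#\chi\lesssim\Ecal^3$.
\end{proof}

Item (iv) for $E_*$ shows that $\int\chi\abs{\partial\Theta_b(U)}^2\to0$, and so $E_0\to0$. From now on the lemma is available with $\Ecal=E_0$. Applying \eqref{sob} to $\chi\theta$ and using (i), we get
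\begin{equation}\label{theta}
\norm{\theta}^2_{L^6(\chi>0)}+\norm{\nabla\theta}^2_{L^2(\chi>0)}\lesssim E_0 .
\end{equation}

\subsection*{Estimates on the fill-in}
Item (iii) for $E_*$ holds for every $\eta$. It shows that $\rho\to0$ in measure on $\Omega$ and that $\nabla U$ is bounded in $L^3(\Omega)$. Also $\bar g\to\delta$ smoothly on compact subsets of $\Omega$. By interior estimates, $U-U(0)$ and $\psi$ subconverge smoothly on such subsets. Hence $\rho\to0$ locally uniformly in $\Omega$. The differential of the limit of $U-U(0)$ lies in $SO(3)$ at every point, so this limit is a rotation.

We now use up the rigid motion to arrange that
\begin{equation}\label{normal}
\xi(0)=0\qquad\mbox{and}\qquad d\xi(0)\mbox{ is symmetric},
\end{equation}
with $d\xi(0)\to0$. Then $\xi\to0$ smoothly on compact subsets of $\Omega$, and by the $L^3$ bound also in $H^1(\Omega)$. Moreover $\chi=1$ on any fixed compact subset of $\Omega$. We define the \emph{excess} and its lower-order part by
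\begin{gather*}
E:=E_0+\norm{\xi}_{H^1(\Omega)}^2+\norm{\dot\phi}_{L^2(\Omega)}^2,\\
E_1:=\int\chi\jb{U}^{-2-\tau}\abs{\theta}^2+\norm{\xi}_{H^1(\Omega)}^2+\norm{\dot\phi}_{L^2(\Omega)}^2 .
\end{gather*}
Then $E\to0$. By \eqref{theta} and Lemma \ref{bad}(iv), $E_1\lesssim E$.

On $\Omega$ we have $g=b$. Thus $v$ and $1/\phi_b$ solve the same equation there, and
\[
\div_b(v^2\nabla\xi)=-\div_b\big((v^2-\phi_b^{-2})\nabla x\big).
\]
The spinors $\phi^{-2}\psi$ and $\phi_b^{-2}\psi_b$ are both $b$-harmonic. For a suitable choice of the sign of $\psi$, their difference on compact subsets of $\Omega$ is bounded by $C(\abs{\theta}+\abs{\xi}+\abs{d\xi}+\abs{\dot\phi})$. Interior estimates therefore give
\begin{equation}\label{interior}
\xi,\ \dot\phi,\ \zeta,\ \theta,\ \phi^{-2}\psi-\phi_b^{-2}\psi_b\ =O(E^{1/2})\quad\mbox{in }C^4(\overline{B_{r_3}}).
\end{equation}

The map $U$ may carry part of $M$ into $\Omega$. The next lemma shows that this does no harm.

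\begin{lemma}[Overlap]\label{overlap}
Let $F=F_j$ be functions supported in $\overline\Omega$ that converge in $C^2(\R^3)$ to a function supported in $\overline{B_{r_0}}$. Then $\int_M\chi F(U)^2=o(E)$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be bounded in $C^2$ and supported in $\overline\Omega$. By Lemma \ref{bad}(iv),
\[
\int_M\chi f(U)\,dy=\int_\Omega f\,dx-\int_\Omega\chi f(U)\det dU\,dx+O(E^2).
\]
If $f$ is supported in $B_{r_1}$, the right side is at most $O(E^2)$. Indeed $\chi=1$ on $B_{r_3}$, and $U$ maps this ball diffeomorphically onto a set containing $B_{r_1}$.

For general $f$, note that $d\xi$ is bounded where $\chi>0$, so that there
\[
f(U)\det dU=f+\div_\delta(f\xi)+O\big(\norm{f}_{C^2}(\abs{\xi}^2+\abs{d\xi}^2)\big).
\]
The divergence integrates to zero over $\Omega$, and by Lemma \ref{bad}(iii) the factor $\chi$ can be removed at a cost $O(E^2)$. So the right side is $O(\norm{f}_{C^2}E+E^2)$. To conclude, use a fixed cutoff to split $F^2$ into a part supported in $B_{r_1}$ and a part tending to zero in $C^2$.
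\end{proof}

\begin{lemma}[Conformal factor and displacement]\label{zeta}
We have
\[
\norm{\nabla\zeta}_{L^2}^2\lesssim(E_1E)^{1/2}+o(E)\qquad\mbox{and}\qquad\norm{\zeta}^2_{L^6(\chi>0)}\lesssim E.
\]
Moreover $\xi/E^{1/2}$ is precompact in $H^1(\Omega)$, and $\dot\phi/E^{1/2}$ is precompact in $L^2(\Omega)$, when $E>0$.
\end{lemma}

\begin{proof}
Set $\bar g^{il}:=\langle\nabla u^i,\nabla u^l\rangle$ and $f_b:=q\phi_b^5$. Since $U$ is $\bar g$-harmonic and $x$ is $\bar b$-harmonic, \eqref{conf} gives
\begin{equation}\label{zetaeq}
-\Delta\zeta=\big[q\phi^5-\chi f_b(U)\big]+\chi\big(\bar g^{il}-\bar b^{il}(U)\big)\phi_{b,il}(U)+(1-\chi)\bar g^{il}\phi_{b,il}(U).
\end{equation}
On $\Omega$ the bracket is $O(\abs{\dot\phi}+\abs{\xi}+1-\chi)$. On $M$ it has $L^2$ norm $o(E^{1/2})$ by Lemma \ref{overlap}, and its support has bounded volume. The middle term is $O(\chi\jb{U}^{-2-\tau}\abs{\theta})$. The last term has $L^1$ norm $O(E^2)$ by Lemma \ref{bad}(ii).

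The function $\zeta$ is uniformly bounded. By \eqref{poin}, by \eqref{sob} for $\chi\zeta$, and by Lemma \ref{bad}(i), its $L^6$ norm on $\Omega\cup\{\chi>0\}$ is $\lesssim\norm{\nabla\zeta}_{L^2}+E^{1/2}$. Testing \eqref{zetaeq} with $\zeta$ gives
\[
\norm{\nabla\zeta}_{L^2}^2\lesssim\big(E_1^{1/2}+o(E^{1/2})\big)\big(\norm{\nabla\zeta}_{L^2}+E^{1/2}\big)+E^2 ,
\]
and the two estimates follow.

Next, $\dot\phi=\zeta+\phi_b(U)-\phi_b$, so $\dot\phi=O(E^{1/2})$ in $H^1(\Omega)$. On $\Omega\cap\{\chi>0\}$, the Christoffel symbols of $\bar g$ in the coordinates $y$ differ from those of $\bar b$ at $U$ by $O(\abs{\theta}+\abs{\nabla\theta})$. In the coordinates $x$ they differ from those of $\bar b$ at $x$ by $O(\abs{\dot\phi}+\abs{d\dot\phi})$. Their transformation law gives
\[
\abs{d^2\xi}\lesssim\abs{\theta}+\abs{\nabla\theta}+\abs{\dot\phi}+\abs{d\dot\phi}+\abs{\xi}+\abs{d\xi}.
\]
Hence $\chi\,d\xi=O(E^{1/2})$ in $H^1(\Omega)$, while $(1-\chi)d\xi=O(E^{3/2})$ in $L^2(\Omega)$ by Lemma \ref{bad}(iii). Rellich's theorem completes the proof.
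\end{proof}

\subsection*{Control of the excess by the spinor}
Our expansion of the energy will control the derivative of the spinor directly, but not the Hessian of $U$. The following estimate closes this gap.

\begin{prop}\label{garding}
If $\eta$ is sufficiently small, then $E_0\lesssim\Wcal$, where
\[
\Wcal:=\int\chi\big(\abs{\omega-\omega_b(U)}^2+\abs{\nabla(s-s_b(U))}^2\big)+\int(1-\chi)\abs{\nabla\psi}^2+\int(1-\chi)s^2d\bar\Rcal .
\]
\end{prop}

\begin{proof}
Combining \eqref{witten} and \eqref{bkks} with Lemma \ref{flux}, and then using Lemma \ref{bad}(i), we obtain
\[
\int(1-\chi)\Lambda_i\le4\Wcal+C_0\int\rho\abs{\nabla\chi}\abs{\nabla\Theta}\le4\Wcal+C_0\eta E_0 .
\]

On $G$, the vanishing of the torsion and the harmonicity of $U$ read
\[
e_a(P^i_b)-e_b(P^i_a)=(\omega_{abc}-\omega_{bac})P^i_c
\qquad\mbox{and}\qquad
e_a(P^i_a)=\omega_{aac}P^i_c .
\]
Subtract the same equations for the background, and set $\Pi:=P-P_b(U)$. Where $\chi>0$, we find that $\partial_a\Pi^i_b-\partial_b\Pi^i_a$ and $\partial_a\Pi^i_a$ are bounded by
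\[
C_0\abs{\omega-\omega_b(U)}+C_0\eta\abs{\partial\Pi}+\epsilon\jb{y}^{-1-\tau}\abs{\theta}.
\]
For each $i$ we have, in the sense of distributions,
\[
\abs{\partial\Pi^i}^2=(\partial_a\Pi^i_a)^2+\tfrac12\sum_{a,b}(\partial_a\Pi^i_b-\partial_b\Pi^i_a)^2+\partial_a\big(\Pi^i_b\partial_b\Pi^i_a-\Pi^i_a\partial_b\Pi^i_b\big).
\]
Integrate this against $\chi\,dy$. Since $\abs{\Pi}\le2\rho$ on $\Scal$, the divergence contributes at most $C_0\eta E_0$, by Lemma \ref{bad}(i). Altogether $E_0\le C_0\Wcal+C_0\eta E_0+o(E_0)$.
\end{proof}

We now fix $\eta$ accordingly.

\section{Expansion of the energy}

In this section geometric quantities on $N$ refer to $g$. Set $w:=V^{1/2}\phi_b^2/s_b$, so that the $b$-spinor $\Psi_b:=w\phi_b^{-2}\psi_b$ has squared length $V$. Its analogue on $N$ is $w(U)\phi^{-2}\psi$. We modify this spinor, and the map $U$, so that they agree with the background on $B_{r_1}$. Let $\vartheta$ be a fixed cutoff, equal to $0$ on $B_{r_1}$ and to $1$ off $B_{r_2}$. On $B_{r_3}$ set
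\[
\tilde U:=x+\vartheta\xi\qquad\mbox{and}\qquad\Psi:=\Psi_b+\vartheta\big(w(U)\phi^{-2}\psi-\Psi_b\big).
\]
Elsewhere set $\tilde U:=U$ and $\Psi:=w(U)\phi^{-2}\psi$. Then $\sV:=\abs{\Psi}^2$ is comparable to $s^2$. The maps $U$ and $\tilde U$ carry $B_{r_3}$ diffeomorphically onto the same set, so Lemma \ref{bad}(iv) holds for $\tilde U$ with the same $Y$. In this section the coordinates $y$ are those of $\tilde U$.

Where $\chi>0$, we describe $(g,\Psi)$ by the triple $\Xi:=(g_{il},\sV,\mathsf a)$. Here $g_{il}$ are the components of $g$ in the coordinates $y$, and $\mathsf a\in\mathfrak{so}(3)$ is the logarithm of the rotation factor in the polar decomposition of the frame of $\Psi$. The values of $\Xi$, and those of its background counterpart $\Xi_b$, lie in a fixed compact convex set of nondegenerate triples. Write
\[
Z=(h,V',\mathsf a'):=\Xi-\Xi_b(y).
\]
Off $B_{r_2}$, $Z$ is a function of $(y,\theta,\zeta)$ that vanishes when $\theta=\zeta=0$. On $B_{r_3}$ it is $O(E^{1/2})$ in $C^2$, by \eqref{interior}, and it vanishes on $B_{r_1}$. By \eqref{theta} and Lemma \ref{zeta},
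\begin{equation}\label{Z}
\norm{Z}_{L^6(\chi>0)}^2+\norm{\partial Z}_{L^2(\chi>0)}^2\lesssim E .
\end{equation}

\subsection*{An exact formula}
Define the Lipschitz vector field $\sX:=\chi X^i(y)\partial_i$ on $N$, and set $\sS:=\Lo_{\sX}g$. Since $k$ is trace-free,
\[
\int\langle k,\sS\rangle+2\int\langle\sX,\div k\rangle=0 .
\]
Add this to the spinor formula \eqref{lich} for $m[g]$, insert \eqref{measures}, and complete the square in $k$. The result is
\begin{equation}\label{master}
16\pi m[g]=4\int\big(\abs{\nabla\Psi}^2-\abs{D\Psi}^2\big)-\int\frac{\abs{\sS}^2}{4\sV}+\Mcal+\mathcal I,
\end{equation}
where $D$ is the Dirac operator,
\begin{align*}
\Mcal&:=\int\sV\Big\lvert k+\frac{\sS}{2\sV}\Big\rvert^2+2\int\big(\sV\,d\mu+\langle\sX,dJ\rangle\big),\\
\mathcal I&:=\int_\Omega\big(8q\sV+2\langle\div_b\kappa,\sX\rangle\big)\,dv_b,
\end{align*}
and quotients by $\sV$ are understood to vanish where $\chi=0$. Because $\abs{\sX}\le\epsilon\sV$ and $\abs{dJ}\le d\mu$, the second term of $\Mcal$ is at least $\int\sV\,d\mu\ge0$. The same formula holds for the background, with $\chi=1$, $\Mcal=0$, and a last term that we call $\mathcal I_b$.

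In the gauge defined by $\Psi$, the components of $2(\det g)^{1/4}\nabla\Psi$ are $\Gamma(\Xi)\partial\Xi$, with $\Gamma(\Xi)$ a linear map depending smoothly on $\Xi$. Those of $2(\det g)^{1/4}D\Psi$ are $\Dcal\Gamma(\Xi)\partial\Xi$, with $\Dcal$ a constant linear map. Set
\begin{gather*}
\sA(\Xi)[p,p]:=\abs{\Gamma(\Xi)p}^2-\abs{\Dcal\Gamma(\Xi)p}^2,\qquad
\sB:=\frac{\abs{\Lo_{X(y)}g}^2}{4\sV}\sqrt{\det g},\\
\sL:=\sA(\Xi)[\partial\Xi,\partial\Xi]-\sB .
\end{gather*}
By the Lichnerowicz formula, the sum of $\sL$ and the density of $\Acal[g,\sV,X]$ is a coordinate divergence. The Euler--Lagrange expression of $\sL$ at $\Xi_b$ is therefore $Z\mapsto-T\cdot h-\sR V'$. Here $(T,\sR,\sJ)$ are the variational derivatives of $\Acal$ at $(b,V,X)$ with respect to its three arguments. Explicitly,
\[
\sR=8q\sqrt{\det b}\qquad\mbox{and}\qquad\sJ=2\div_b\kappa\,\sqrt{\det b}.
\]
All three vanish on $M$, because the background is stationary vacuum there. They converge in $C^2$ to limits supported in $\overline{B_{r_0}}$. Diffeomorphism invariance of $\Acal$ gives
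\begin{equation}\label{bianchi}
\int_\Omega\big(T\cdot L_Wb+\sR\,W(V)+\sJ\cdot[W,X]\big)\,dx=0
\end{equation}
for every vector field $W\in H^1(\Omega)$.

\begin{prop}[Expansion]\label{expand}
We have
\begin{align*}
16\pi(m[g]-m[b])={}&\Mcal+4\int(1-\chi)\abs{\nabla\Psi}^2\\
&+\int\chi\Big(\abs{\Gamma(\Xi)\partial Z}^2-\abs{\Dcal\Gamma(\Xi)\partial Z}^2+\sK\Big)dy+o(E),
\end{align*}
where
\[
\sK:=2\big(\sA(\Xi)-\sA(\Xi_b)\big)[\partial\Xi_b,\partial Z]+\big(\sA(\Xi)-\sA(\Xi_b)-\sA'(\Xi_b)Z\big)[\partial\Xi_b,\partial\Xi_b].
\]
\end{prop}

\begin{proof}
Off $B_{r_2}$ we have
\begin{equation}\label{dirac}
D\Psi=\nabla\log w(U)\cdot\Psi,
\end{equation}
so $\int(1-\chi)\abs{D\Psi}^2=O(E^2)$ by Lemma \ref{bad}(ii). The densities $\abs{\sS}^2dv_g/4\sV$ and $\chi\sB\,dy$ differ only on $\Scal$. There both are bounded by $\epsilon(1+\abs{\partial Z}^2+\abs{\nabla\chi}^2)$, whose integral over $\Scal$ is $o(E)$. Hence \eqref{master} becomes
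\[
16\pi m[g]=\Mcal+4\int(1-\chi)\abs{\nabla\Psi}^2+\int\chi\sL\,dy+\mathcal I+o(E).
\]

Let $\sL_0(y)$ and $\sL_1(y)[Z,\partial Z]$ be the terms of order zero and one in the Taylor expansion of $\sL$ at $\Xi_b$. Since $\norm{X}_{1,\tau}\to0$,
\[
\sL=\sL_0+\sL_1+\sA(\Xi)[\partial Z,\partial Z]+\sK+O\big(\epsilon\abs{\partial Z}^2+\epsilon\jb{y}^{-2-2\tau}\abs{Z}^2\big).
\]
The error integrates to $o(E)$, by \eqref{Z}. By Lemma \ref{bad}(iv),
\[
\int\chi\sL_0\,dy=\int_{\R^3}\sL_0\,dx+O(E^2)=16\pi m[b]-\mathcal I_b+O(E^2).
\]
It remains to show that $\int\chi\sL_1\,dy+\mathcal I-\mathcal I_b=o(E)$.

Integration by parts, with $\int\abs{\nabla\chi}\lesssim E^2$, gives
\[
\int\chi\sL_1\,dy=-\int\chi\big(T(y)\cdot h+\sR(y)V'\big)\,dy+O(E^2).
\]
The part of this integral over $M$ is $o(E)$, by Lemma \ref{overlap}, \eqref{Z}, and the Cauchy--Schwarz inequality.

On $\Omega$ set $W:=\tilde U-x$, $\ell:=\abs{W}+\abs{dW}$, and $\dot V:=\sV-V(x)$. These vanish on $B_{r_1}$, as do $Z$ and $\sX-X$. Since $g=b$ on $\Omega$, where $\chi>0$ we have
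\begin{equation}\label{gauge}
\begin{gathered}
h=-L_Wb+O(\ell^2),\qquad V'=\dot V-W(V)+O(\ell^2),\\
X^i(y)\partial_i=X+[W,X]+O(\ell^2).
\end{gathered}
\end{equation}
Off $B_{r_1}$ the coefficients $T,\sR,\sJ$ are $O(\epsilon)$. Their values at $x$ and at $\tilde U(x)$ differ by $O(\epsilon\abs{W}+\abs{W}^2)$: for small $\abs{W}$ the segment joining these points avoids $\overline{B_{r_0}}$, and otherwise the coefficients are bounded. Also $dy=(1+O(\ell))\,dx$.

We may therefore substitute \eqref{gauge}, evaluate the coefficients at $x$, and replace $dy$ by $dx$, at a cost
\[
C\int_{\Omega\cap\{\chi>0\}}\big(\epsilon\ell^2+\epsilon\abs{Z}^2+\abs{W}^2\abs{Z}\big)=o(E).
\]
We may then replace $\chi$ by $1$ at a cost $C\int_{\Omega\cap\{\chi<1\}}(1+\ell)=O(E^2)$. Up to $o(E)$, this leaves
\begin{gather*}
\int\chi\sL_1\,dy=\int_\Omega\big(T\cdot L_Wb-\sR\dot V+\sR\,W(V)\big)\,dx,\\
\mathcal I-\mathcal I_b=\int_\Omega\big(\sR\dot V+\sJ\cdot[W,X]\big)\,dx.
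\end{gather*}
The sum vanishes by \eqref{bianchi}.
\end{proof}

The estimate of $\sS$ on $\Scal$ in this proof, together with \eqref{conf}, also shows that
\begin{equation}\label{badR}
\int(1-\chi)s^2d\bar\Rcal\lesssim\Mcal+o(E).
\end{equation}
In the same way, comparing components in the coordinates $y$, we get
\begin{equation}\label{kest}
\norm{k-\kappa(y)}^2_{L^2(\chi>0)}\lesssim\Mcal+E .
\end{equation}

\begin{lemma}[Matter and momentum]\label{mom}
We have $\Mcal\lesssim E$ and $\abs{\pp}^2=o(E)$. Moreover $E>0$.
\end{lemma}

\begin{proof}
By Proposition \ref{expand}, \eqref{Z}, and \eqref{contra},
\begin{equation}\label{Mest}
\Mcal\lesssim E+\min\{\abs{\pp}^2,\epsilon\}.
\end{equation}
Thus $E':=E+\Mcal$ tends to zero. For $W:=\chi\,\partial/\partial y^i$ the divergence theorem gives
\[
8\pi\pp_i=\frac12\int\langle k,\Lo_Wg\rangle+\int_\Omega\langle W,\div_b\kappa\rangle+\int\langle W,dJ\rangle .
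\]
The same formula holds for the background. Its momentum is zero, because the energy-momentum of a stationary vacuum end is parallel to the limit of the Killing field at infinity \cite{BC}.

Since $\bar b\to\delta$, both $\Lo_{\partial_i}b=\phi_b^4\Lo_{\partial_i}\bar b$ and $\kappa$ are $O(\epsilon\jb{y}^{-1-\tau})$. On $\{\chi>0\}$, the tensors $\Lo_Wg$ and $k$ differ from them by $O(E'^{1/2})$ in $L^2$, by \eqref{Z}, Lemma \ref{bad}(i), and \eqref{kest}. The integral over $\Omega$ differs from its background value by $o(E^{1/2})$, and the last integral is $O(\Mcal)$. Subtracting the two formulas and using Lemma \ref{bad}(iv), we get $\abs{\pp}\lesssim\epsilon E'^{1/2}+E'$. So $\abs{\pp}^2=o(E')$, and with \eqref{Mest} this gives the two estimates.

Suppose that $E=0$. Then $\Scal$ has no interior, so $\chi\equiv1$ by connectedness. Also $\theta$, $\zeta$, and $\xi$ vanish. Thus $U$ is a proper local diffeomorphism onto $\R^3$, hence a diffeomorphism. It is the identity on $\Omega$, and $g=U^*b$. Since $\Mcal=0$, we also have $k=U^*\kappa$. This says that $(g,k)$ is equivalent to $(b,\kappa)$, contrary to our assumption.
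\end{proof}

\section{The second variation at Schwarzschild}

Here $V_0=(r-1)/(r+1)$ on all of $\{r\ge1\}$. Let $\dot H^1$ be the completion of $C_c^\infty(\R^3)$ in the norm $\norm{\partial\,\cdot\,}_{L^2}$. For symmetric tensors $h\in C_c^\infty(\{r>1\})$ set $b_t:=b_0+th$ and
\[
Q(h):=-\frac12\frac{d^2}{dt^2}\Big|_{t=0}\int V_0R_{b_t}\,dv_{b_t}.
\]
Integration by parts and Hardy's inequality show that $Q$ is continuous in the $\dot H^1$ norm. The linearized scalar curvature $R'(h)$ at $b_0$ defines a functional on $\dot H^1$, whose norm we write as $\norm{R'(h)}_*\lesssim\norm{\partial h}_{L^2}$.

\begin{prop}[Null directions]\label{stable}
Suppose that $h\in\dot H^1$ vanishes on $B_{r_1}$, that $R'(h)=0$, and that $Q(h)\le0$. Then the linearization at $b_0$ of the Cotton tensor vanishes on $h$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{Qlower}
Q(h)\ge-C\norm{R'(h)}_*\norm{\partial h}_{L^2}
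\end{equation}
for all $h\in C_c^\infty(\{r>1\})$. For small $t$, solve $8\Delta_{b_t}f_t=R_{b_t}f_t$ on $\{r\ge1\}$, with Neumann condition at $r=1$ and $f_t\to1$ at infinity. Then $f_t=1+tf'+O(t^2)$, where $8\Delta_{b_0}f'=R'(h)$. Hence $\norm{\partial f'}_{L^2}\lesssim\norm{R'(h)}_*$.

The metric $f_t^4b_t$ is scalar-flat. In it the unit sphere is minimal and all larger concentric spheres are strictly mean convex. Writing angle brackets for the mean over the unit sphere, the Penrose inequality gives
\[
m[f_t^4b_t]\ge2\langle f_t^4\rangle^{1/2}\ge2+4\langle f_t-1\rangle .
\]
The gradient of $V_0$ has flux $8\pi$, uniformly distributed over the horizon, and $\int\Delta_{b_t}V_0\,dv_{b_t}=0$. Green's identity for $f_t$ and $V_0$ thus reads
\[
16\pi\big(m[f_t^4b_t]-2-4\langle f_t-1\rangle\big)=-\int V_0R_{b_t}f_t\,dv_{b_t}+8\int(f_t-1)\Delta_{b_t}V_0\,dv_{b_t}.
\]
The term of order $t$ on the right vanishes because $V_0$ is a static potential. The coefficient of $t^2$ is therefore nonnegative:
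\[
Q(h)-\int V_0f'R'(h)+8\int f'\,\Delta'(h)V_0\ge0 .
\]
The last two integrals are $O(\norm{\partial f'}_{L^2}\norm{\partial h}_{L^2})$. This proves \eqref{Qlower}, which extends by continuity to the closure of $C_c^\infty(\{r>1\})$.

Now let $h$ be as in the statement. By \eqref{Qlower}, $Q(h)=0$. Applying \eqref{Qlower} to $h+th_1$ with $h_1\in C_c^\infty(\{r>1\})$, and letting $t\to0$ from either side, we find that $\abs{Q(h,h_1)}\lesssim\norm{R'(h_1)}_*$. By the Hahn--Banach theorem there is $\lambda\in\dot H^1$ with
\[
2Q(h,h_1)=\int\lambda R'(h_1)\,dv_{b_0}\qquad\mbox{for all such }h_1.
\]
Together with $R'(h)=0$, this says that $(h,\lambda)$ is a weak solution on $\{r>1\}$ of the static vacuum equations linearized at $(b_0,V_0)$.

In terms of $\hat g=V^2g$ and $u=\log V$, the static vacuum equations are $\operatorname{Ric}_{\hat g}=2\,du\otimes du$ and $\Delta_{\hat g}u=0$. On any small ball we can add to our solution a Lie derivative along an $H^2$ vector field so that the variation $\hat h$ of $\hat g$ satisfies $\div\hat h=\frac12d\tr\hat h$. The linearized equations then form a system with analytic coefficients whose principal part is the Laplacian. So the modified solution is analytic \cite{Mor}.

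Because $b_0$ is conformally flat, the linearized Cotton tensor is unchanged by Lie derivatives and by conformal variations. It is therefore analytic on $\{r>1\}$. It vanishes on $B_{r_1}$, and hence everywhere.
\end{proof}

\section{Passage to the limit}

We now complete the proof of Theorem \ref{main}.

\subsection*{The limit}
Let $F$ be $\theta$ or $\zeta$. The function $U_\#(\chi F)$ agrees on $Y$ with $F$, regarded as a function of $y$. Off $Y$, it and its gradient have $L^1$ norm
\[
\lesssim\int_\Xcal\big(1+\abs{\nabla F}+\abs{\nabla\chi}\big)=O(E^2).
\]
The same holds for $F=Z$, with $\tilde U$ in place of $U$. Thus $U_\#(\chi F)/E^{1/2}$ is bounded in $W^{1,1}_{loc}$. By \eqref{theta}, Lemma \ref{zeta}, and \eqref{Z}, along a subsequence there is $F_\infty\in\dot H^1$ such that
\begin{equation}\label{conv}
\jb{y}^{-1-\tau/2}\big(1_YF/E^{1/2}-F_\infty\big)\to0\mbox{ in }L^2,\qquad
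1_Y\partial F/E^{1/2}\rightharpoonup\partial F_\infty\mbox{ in }L^2 .
\end{equation}
Here we have used local compactness, the $L^6$ bound, and the fact that the weight lies in $L^3$. By Lemma \ref{zeta} we may also assume that $\xi/E^{1/2}\to\xi_\infty$ in $H^1(\Omega)$ and that $\dot\phi/E^{1/2}\to\zeta_\infty+\xi_\infty(\phi_0)$ in $L^2(\Omega)$. On $B_{r_3}$ all these limits hold in $C^1$, by \eqref{interior}. Write $\theta_\infty=(\Pi_\infty,s_\infty)$.

\subsection*{The linearized equations}
Call a quantity on $Y$ \emph{negligible} if it is $O(\epsilon\abs{F}+\abs{F}^2)$ for some $F$ that is $O(E^{1/2})$ in $L^2_{loc}$. Such a quantity is $o(E^{1/2})$ in $L^1_{loc}$.

Take $f\in C_c^\infty(\R^3)$. Test the first equation of \eqref{witten} with $f(U)$, and subtract the corresponding identity for the background. The sets $\{\chi=0\}$, $\Xcal$, and $\R^3\setminus Y$, and the measure $d\mu$, contribute $O(E)$, by Lemma \ref{bad}, \eqref{badR}, \eqref{kest}, and Lemma \ref{mom}. On $Y$ the remaining terms on the right differ from their background values by negligible quantities. This follows from \eqref{conf} and \eqref{kest}, since $\nabla\psi_b$ and $\kappa$ tend to zero. Dividing by $E^{1/2}$, we get $\int\partial f\cdot\partial s_\infty=0$. Hence $s_\infty=0$.

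The Dirac equation, in the form \eqref{framedirac}, and the equations $\Delta_{\bar g}u^i=0$ are linear in $\partial\Theta$, with coefficients smooth in $\Theta$. Subtracting their background versions, we obtain their linearizations at $(I,1)$ up to negligible terms. Since $s_\infty=0$, the limit $\Pi=\Pi_\infty$ satisfies
\[
\partial_i\Pi^i_a=\partial_a\tr\Pi,\qquad\varepsilon_{abc}\partial_a\Pi^c_b=0,\qquad\partial_a\Pi^i_a=0 .
\]
The first and third equations give $\Delta\tr\Pi=0$, so $\tr\Pi=0$ and both divergences of $\Pi$ vanish. The vector field dual to the skew part of $\Pi$ is then free of curl and divergence, so it is zero. Thus $\Pi_\infty$ is symmetric, trace-free, and divergence-free. The variation of $\bar g$ is $-2\Pi_\infty$.

Next test \eqref{zetaeq} with $f(U)$, where $f\in C_c^\infty(\{r>1/2\})$. Away from $\overline{B_{1/2}}$ the function $q$ tends to zero in $C^1$. So on $\Omega\cap\{f(U)\ne0\}$ the bracket in \eqref{zetaeq} is
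\[
O\big(\epsilon\abs{\dot\phi}+\epsilon\abs{\xi}+\abs{\xi}^2+1-\chi\big).
\]
On $M$ it is controlled by Lemma \ref{overlap}. In the limit,
\begin{equation}\label{zetalim}
\Delta_\delta\zeta_\infty+2(\Pi_\infty)^i_l\,\phi_{0,il}=0\qquad\mbox{on }\{r>1/2\}.
\end{equation}

In the coordinates given by $U$, the normalized limit of $g-b$ is
\[
h^U:=-2\phi_0^4\Pi_\infty+4\phi_0^3\zeta_\infty\delta .
\]
By the conformal transformation law for scalar curvature, \eqref{zetalim} says that $R'(h^U)=0$ on $\{r>1/2\}$. As in \eqref{gauge}, we have $h^U=-L_{\xi_\infty}b_0$ on $\Omega$, and the metric component of $Z_\infty$ is
\[
h_\infty=h^U+L_{(1-\vartheta)\xi_\infty}b_0 .
\]
It vanishes on $B_{r_1}$ and satisfies $R'(h_\infty)=0$.

\subsection*{The limit vanishes}
By \eqref{contra} and Lemma \ref{mom}, the left side in Proposition \ref{expand} is at most $o(E)$. We divide by $E$ and examine the terms on the right.

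By \eqref{dirac}, off $B_{r_2}$ the quantity $\Dcal\Gamma(\Xi)\partial\Xi$ is a function of $(y,\Xi)$ alone, and the same function for the background. Hence $\Dcal\Gamma(\Xi)\partial Z$ is a function of $(y,Z)$ that vanishes at $Z=0$ and has $Z$-derivatives $O(\jb{y}^{-1-\tau})$. By \eqref{conv} and the $C^1$ convergence on $B_{r_3}$, the function $1_Y\Dcal\Gamma(\Xi)\partial Z/E^{1/2}$ converges strongly in $L^2$.

Likewise $E^{-1}\int_Y\sK$ converges, because each term of $\sK$ contains a factor $\jb{y}^{-1-\tau}Z$ and at most one factor $\partial Z$. These two terms contribute $O(E^2)$ on $\Xcal$. The remaining terms are nonnegative, and $1_Y\Gamma(\Xi)\partial Z/E^{1/2}$ converges weakly in $L^2$. By lower semicontinuity,
\[
\int_{\R^3}\sL_2(Z_\infty)\le0,
\]
where $\sL_2$ is the quadratic term in the Taylor expansion of $\sA(\Xi)[\partial\Xi,\partial\Xi]$ at the triple determined by $(b_0,V_0)$.

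Since $\sA(\Xi)[\partial\Xi,\partial\Xi]+\sV R\sqrt{\det g}$ is a divergence, we have
\[
\int\sL_2(Z)=Q(h)-\int V'R'(h)\,dv_{b_0}
\]
for $Z\in C_c^\infty(\{r>r_0\})$, and by continuity for $Z_\infty$. Thus $Q(h_\infty)\le0$.

By Proposition \ref{stable}, the linearized Cotton tensor vanishes on $h_\infty$. By its invariance properties, its linearization at $\delta$ then vanishes on $\Pi_\infty$. For a trace-free, divergence-free tensor this means $\operatorname{curl}\Delta\Pi_\infty=0$, and taking the Fourier transform shows that $\Pi_\infty=0$.

Now $\zeta_\infty$ is harmonic on $\{r>1/2\}$, by \eqref{zetalim}. The relation $h^U=-L_{\xi_\infty}b_0$ shows that $\xi_\infty$ is the restriction to $\Omega$ of a conformal Killing field of $\R^3$, and that
\[
\zeta_\infty=-\xi_\infty(\phi_0)-\tfrac16\phi_0\div_\delta\xi_\infty\qquad\mbox{on }\Omega.
\]
By analyticity this identity persists on $\{r>1/2\}$. Since $\zeta_\infty\in L^6$, the behavior at infinity forces the affine function $\div_\delta\xi_\infty$ first to be constant and then to be zero. So $\xi_\infty$ is a Euclidean Killing field, and it vanishes by \eqref{normal}. It follows that $\zeta_\infty=0$ as well. Thus all the limits vanish.

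\subsection*{Conclusion}
We now have $E_1=o(E)$. Hence $E_0=(1-o(1))E$, and Lemma \ref{zeta} gives $\norm{\nabla\zeta}_{L^2}^2=o(E)$. The terms involving $\Dcal$ and $\sK$ in Proposition \ref{expand} are $o(E)$, so
\begin{equation}\label{allsmall}
\Mcal+\int(1-\chi)\abs{\nabla\Psi}^2+\int\chi\abs{\Gamma(\Xi)\partial Z}^2=o(E).
\end{equation}
We claim that $\Wcal=o(E)$.

The last term of $\Wcal$ is $o(E)$ by \eqref{badR}. For the middle term, off $B_{r_2}$ the conformal transformation law for the spin connection gives
\[
\abs{\nabla^{\bar g}\psi}\lesssim\abs{\nabla^g\Psi}+\abs{\nabla\zeta}+\jb{U}^{-1}\abs{\nabla U}.
\]
So this term is $o(E)$ by \eqref{allsmall} and Lemma \ref{bad}(ii).

For the first term, the same law expresses $(\omega,\partial s)$ on $\{\chi>0\}\setminus B_{r_2}$ as a linear function of $(\Gamma(\Xi)\partial\Xi,\partial\phi,\partial w)$, with coefficients smooth in $(\Theta,\phi,w)$. Subtracting the background,
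\[
\abs{\omega-\omega_b(U)}+\abs{\nabla(s-s_b(U))}\lesssim\abs{\Gamma(\Xi)\partial Z}+\abs{\nabla\zeta}+\jb{y}^{-1-\tau}(\abs{\theta}+\abs{\zeta}).
\]
The square of the right side has integral $o(E)$ against $\chi$, by \eqref{allsmall} and \eqref{conv}. On $B_{r_2}$ we have $\theta=o(E^{1/2})$ in $C^1$. This proves the claim.

Proposition \ref{garding} now gives $E_0=o(E)$. This contradicts $E_0=(1-o(1))E$, since $E>0$, and Theorem \ref{main} is proved. \qed

\section{Application to Kerr}

By scaling assume that $\mathsf m=2$. In Boyer--Lindquist coordinates $(\mathsf r,\alpha,\varphi)$ set
\[
\mathsf D:=\mathsf r^2-4\mathsf r+a^2,\qquad
\mathsf P:=\mathsf r^2+a^2\cos^2\alpha,\qquad
\mathsf Q:=(\mathsf r^2+a^2)^2-a^2\mathsf D\sin^2\alpha .
\]
The Kerr metric corresponds to the triple
\[
b=\frac{\mathsf P}{\mathsf D}\,d\mathsf r^2+\mathsf P\,d\alpha^2+\frac{\mathsf Q}{\mathsf P}\sin^2\alpha\,d\varphi^2,\qquad
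V^2=\frac{\mathsf P\mathsf D}{\mathsf Q},\qquad
X=-\frac{4a\mathsf r}{\mathsf Q}\,\partial_\varphi .
\]
Nothing depends on $\varphi$, so $\div_bX=0$. Define $r>1$ by $\mathsf r=(1+r)^2/r$, and let $\Omega$ be the ball whose boundary is $\{\mathsf r=\mathsf r_*\}$.

In the associated Cartesian coordinates on $M$, the triple is smooth and equals $(b_0,V_0,0)$ when $a=0$. The $i$th derivatives of its difference from $(b_0,V_0,0)$ are $O(\abs{a}r^{-2-i})$. Hence Theorem \ref{main} applies for small $\abs{a}$. For such $a$ the coordinate spheres in $M$ are all strictly mean convex, so $\Sigma$ is outer-minimizing. Since $m[b]=\mathsf m$, Corollary \ref{kerr} follows. \qed

\appendix

\section{Spinors and frames}\label{app}

In dimension three the spinor bundle is a quaternionic line bundle. A nonzero spinor $\psi$ determines an oriented orthonormal frame $e_a$. It is determined up to sign by this frame and its length $s$, and right multiplication by a unit quaternion rotates the frame. In these terms
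\[
\abs{\nabla\psi}^2=\abs{\nabla s}^2+\tfrac18s^2\sum\omega_{abc}^2,
\]
and the Dirac equation $D\psi=0$ is equivalent to
\begin{equation}\label{framedirac}
\div(s^2e_a)=0\quad(a=1,2,3)\qquad\mbox{and}\qquad\sum_ae^a\wedge de^a=0 .
\end{equation}
If $g=\phi^4\bar g$ and $\psi$ is $\bar g$-harmonic, then $\phi^{-2}\psi$ is $g$-harmonic. The two spin connections differ by a term linear in $d\log\phi$.

The Lichnerowicz formula states that $4(\abs{\nabla\Psi}^2-\abs{D\Psi}^2)+R\abs{\Psi}^2$ is a divergence for every spinor $\Psi$. Suppose that $\Psi$ is Lipschitz and tends to a constant unit spinor at a rate $\tau'>1/2$, with one more order of decay for its derivative. Integrating the formula, with the corner term included in $\Rcal$, gives \cite{Wit,ST,LL}
\begin{equation}\label{lich}
16\pi m[g]=4\int\big(\abs{\nabla\Psi}^2-\abs{D\Psi}^2\big)+\int\abs{\Psi}^2d\Rcal .
\end{equation}

The last lemma compares the integrands of \eqref{witten} and \eqref{bkks} on the good set. We use the notation of Section 3, and all quantities refer to $\bar g$.

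\begin{lemma}[Comparison of fluxes]\label{flux}
For each $i$,
\[
\Big\lvert\int\chi\big(\Lambda_i-4\abs{\nabla\psi}^2\big)+\int\chi\big(\abs{\nabla u^i}-s^2\big)\,d\bar\Rcal\Big\rvert
\le C_0\int\rho\abs{\nabla\chi}\abs{\nabla\Theta}.
\]
\end{lemma}

\begin{proof}
Take $i=3$ and write $u=u^3$. On $G$ choose an orthonormal frame $f_a=O_{ab}e_b$ with $f_3=\nabla u/\abs{\nabla u}$, where the rotation $O$ is a smooth function of $P$ and equals $I$ at $P=I$. Set
\[
\mathbf F:=2\abs{\nabla u}\sum_a\nabla_{f_a}f_a .
\]
Let $\mathbf t$ be the part of $\nabla_{f_1}f_1+\nabla_{f_2}f_2$ tangent to the level sets of $u$. Since $u$ is harmonic,
\[
\mathbf F=2\nabla\abs{\nabla u}+2\abs{\nabla u}\,\mathbf t.
\]
The divergence of $\mathbf t$ within a level set is the Gauss curvature $K$ of that level set, so $\div(\abs{\nabla u}\,\mathbf t)=\abs{\nabla u}K$. Stern's identity \cite{Stern},
\[
2\Delta\abs{\nabla u}=\Lambda_3+(R-2K)\abs{\nabla u},
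\]
then gives $\div\mathbf F=\Lambda_3+\abs{\nabla u}R$ away from $\Sigma$.

Under a change of frame we have
\begin{equation}\label{change}
\sum_a\nabla_{f_a}f_a=\sum_a\nabla_{e_a}e_a+O_{ac}\,e_c(O_{ab})\,e_b .
\end{equation}
For a frame adapted to the equidistant surfaces of $\Sigma$, the normal component of $\sum_a\nabla_{e_a}e_a$ is $-H$. The normal component of the last term in \eqref{change} then involves only tangential derivatives, so it does not jump across $\Sigma$. Hence $\div\mathbf F=\Lambda_3+\abs{\nabla u}\bar\Rcal$ as distributions on $G$.

Return to the frame of $\psi$. By \eqref{framedirac},
\[
\sum_a\nabla_{e_a}e_a=-\sum_a(\div e_a)e_a=\nabla\log s^2.
\]
Let $A$ be the skew part of $O$, and let $\mathbf G$ be twice the divergence, in its first slot, of the bivector $A_{ab}\,e_a\otimes e_b$. Then $\mathbf G$ is weakly divergence-free and has no flux through large spheres. Since $\abs{\nabla u}$ and $s^2$ are both $1+O(\rho)$, formula \eqref{change} gives
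\[
\mathbf F-2\nabla s^2-\mathbf G=O(\rho\abs{\nabla\Theta}).
\]
By \eqref{witten}, the divergence of the left side is $\Lambda_3-4\abs{\nabla\psi}^2+(\abs{\nabla u}-s^2)\bar\Rcal$. Integrating against $\chi$ proves the lemma.
\end{proof}

\end{document}
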